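\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{\bf Error terms for billiards in L-shaped tables with barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Mo}{\mathcal M^\circ}
\newcommand{\K}{\mathcal K}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\maketitle

\begin{abstract}
We prove that large circles equidistribute at an exponential rate in the genus two eigenform loci of nonsquare discriminant, and more generally in every nonarithmetic orbit closure of complex dimension three, starting from any surface whose orbit is not closed. As a consequence, Bainbridge's asymptotic formulas for L-shaped tables with barriers hold with a power-saving error term.
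\end{abstract}

\tableofcontents

\section{Introduction}

Given $a,b>1$ and $0<t<1$, form a billiard table $P=P(a,b,t)$ from the union of the rectangles $[0,a]\times[0,1]$ and $[0,1]\times[0,b]$ by inserting a barrier along $[1-t,1]\times\{1\}$. A trajectory which enters one of the six right-angled corners turns back on itself, and a trajectory which hits the tip of the barrier stops. We call a trajectory from the tip to itself \emph{odd} if it meets the vertical sides an odd number of times. Ignoring orientations, we count
\begin{align*}
N_{\rm c}(P,L)&=\#\{\text{maximal bands of primitive periodic trajectories of length}\le L\},\\
N^1_{\rm s}(P,L)&=\#\{\text{odd trajectories of length}\le L\text{ which enter a corner}\},\\
N^2_{\rm s}(P,L)&=\#\{\text{odd trajectories of length}\le L\text{ which avoid the corners}\}.
\end{align*}
For certain quadratic irrationals $a$ and $b$, Bainbridge \cite{Ba} determined the growth of these functions up to an error $o(L^2)$. We will show that the error is smaller by a power of $L$.

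\begin{theorem}\label{thm:billiards}
Let $a=x+z\sqrt d$ and $b=y+z\sqrt d$, where $x,y,z\in\Q$, $x+y=1$, $z\ne0$, and $d\in\mathbb N$ is not a square. There is a $\kappa=\kappa(a,b)>0$ such that for every $t\in(0,1)$ with
\begin{equation}\label{eq:exception}
(a,b,t)\ne\left(\frac{1+\sqrt5}2,\frac{1+\sqrt5}2,\frac{5-\sqrt5}{10}\right),
\end{equation}
the table $P=P(a,b,t)$ satisfies
\begin{align*}
N_{\rm c}(P,L)&=\frac{15}{8\pi\Area(P)}L^2+O_P(L^{2-\kappa}),\\
N^1_{\rm s}(P,L)&=\frac{27\pi}{64\Area(P)}L^2+O_P(L^{2-\kappa}),\\
N^2_{\rm s}(P,L)&=\frac{5\pi}{64\Area(P)}L^2+O_P(L^{2-\kappa}).
\end{align*}
\end{theorem}

\begin{remark}
No Diophantine condition is placed on $t$, and $\kappa$ does not depend on $t$. The proof uses compactness arguments and gives no numerical value for $\kappa$. Our normalizations are compared with those of \cite{Ba} in \S\ref{sec:billiards}.
\end{remark}

\paragraph{Spaces of Abelian differentials.}
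The group $G={\rm SL}_2\R$ acts on each stratum of unit area Abelian differentials. We always label the zeros. By \cite{EMi,EMM}, an orbit closure $\M$ is the unit area part of a locus cut out by real linear equations in period coordinates, and it carries a natural ergodic probability measure $\mu$. The smallest field $\kk$ over which the equations can be written is a number field \cite{Wr}. We call $\M$ a \emph{nonarithmetic threefold} if the linear locus has complex dimension three and $\kk\ne\Q$. Such an $\M$ contains finitely many closed orbits \cite{LNW}, and we write $\Mo$ for their complement.

The basic examples are the loci $\Omega_1E_D(1,1)$ of genus two eigenforms with two simple zeros and nonsquare discriminant $D$. The only closed orbit in any of them is that of the regular decagon, for $D=5$ \cite{Mc2}. The three-dimensional Prym eigenform loci of nonsquare discriminant give examples in higher genus.

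\paragraph{Counting functions.}
Fix one of the following types of object on the surfaces $x\in\M$:
\begin{itemize}
\item maximal cylinders;
\item saddle connections between two prescribed zeros, which may coincide;
\item in genus two, saddle connections between distinct zeros which are preserved by the hyperelliptic involution, or else pairs of them which are exchanged by it.
\end{itemize}
Each object has two holonomy vectors $\pm v$. Let $\Lambda(x)$ be the collection of these vectors, taken with multiplicity. For an arc $\Theta\subset\R/2\pi\Z$, let $N(x,L,\Theta)$ be half the number of vectors in $\Lambda(x)$ with length at most $L$ and argument in $\Theta$. We omit $\Theta$ when it is the whole circle. The \emph{Siegel--Veech constant} $c$ is defined by $\int N(x,L)\,d\mu(x)=\pi cL^2$.

\begin{theorem}\label{thm:counting}
For each nonarithmetic threefold $\M$ there is a $\kappa>0$ such that
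\[
N(x,L,\Theta)=\frac{c\,|\Theta|}2L^2+O(L^{2-\kappa})
\]
for every $x\in\Mo$, every arc $\Theta$, and every $L\ge1$. The implied constant is uniform in $\Theta$, and in $x$ on compact subsets of $\Mo$.
\end{theorem}

In genus two, write $N_{\rm c}$ for the count of cylinders, and $N^1_{\rm s}$ and $N^2_{\rm s}$ for the two counts in the last item above. Their constants are given by \cite[Theorems~1.2 and~1.3]{Ba}, so we get:

\begin{cor}\label{cor:genus2}
For each nonsquare $D$ there is a $\kappa>0$ such that every $x\in\Omega_1E_D(1,1)$ outside the orbit of the decagon satisfies
\begin{gather*}
N_{\rm c}(x,L)=\frac{15}\pi L^2+O_x(L^{2-\kappa}),\\
N^1_{\rm s}(x,L)=\frac{27\pi}8L^2+O_x(L^{2-\kappa}),\qquad
N^2_{\rm s}(x,L)=\frac{5\pi}8L^2+O_x(L^{2-\kappa}).
\end{gather*}
\end{cor}

\paragraph{Uniform distribution of circles.}
These counts come from a rate of equidistribution, which is the main result of the paper. Let
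\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\]
In \S\ref{sec:background} we give $\M$ a natural Riemannian metric. Let $\|\phi\|_{\Lip}$ be the sum of $\sup|\phi|$ and the Lipschitz constant of $\phi$.

\begin{theorem}\label{thm:circles}
For each nonarithmetic threefold $\M$ there is a $\kappa_0>0$ with the following property. If $Q\subset\Mo$ is compact, then
\[
\left|\int_\Theta\phi(a_tr_\theta x)\,d\theta-|\Theta|\int_\M\phi\,d\mu\right|\le C(Q)\,\|\phi\|_{\Lip}\,e^{-\kappa_0t}
\]
for all $x\in Q$, all $t\ge0$, all arcs $\Theta$, and all bounded Lipschitz functions $\phi$.
\end{theorem}

\paragraph{Outline of proof of Theorem~\ref{thm:circles}.}
The $G$-orbits in $\M$ are transverse to the two-dimensional leaves of the kernel foliation. The problem is to show that a large circle spreads out along these leaves.
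\begin{enumerate}
\item In \S\ref{sec:veech} we show that the Veech groups of surfaces in $\Mo$ grow uniformly more slowly than lattices. Here we use a Galois conjugate of the tangent bundle of $\M$.
\item In \S\ref{sec:closing} we show that all very close returns of an orbit are exact returns of a single nearby orbit. By the first step, there are few of them.
\item In \S\ref{sec:correlations} we measure the concentration of a density by its pair correlation along the kernel foliation. The second step gives a small gain at one very small scale. Averaging over balls in $G$ turns this into a nearly optimal bound at a larger scale.
\item In \S\ref{sec:circles} we combine this bound with the spectral gap of $L^2(\mu)$.
\end{enumerate}
Theorems~\ref{thm:counting} and~\ref{thm:billiards} are deduced in \S\ref{sec:counting} and \S\ref{sec:billiards}.

\paragraph{Notation.}
We write $X\prec Y$ if $|X|\le CY$ for a constant $C$, which depends only on $\M$ unless we say otherwise. The closed disk of radius $r$ about $0\in\R^2$ is $\Delta_r$. We set $K={\rm SO}_2\R$ and $G_R=\{g\in G:\|g\|\le R\}$, using the operator norm. Note that $\|g^{-1}\|=\|g\|$. For $R\ge2$ the Haar measure $|G_R|$ is comparable to $R^2$, and $m_R$ denotes normalized Haar measure on $G_R$. Finally,
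\[
A_tf(x)=\frac1{2\pi}\int_0^{2\pi}f(a_tr_\theta x)\,d\theta .
\]

\paragraph{Notes and references.}
Without error terms, equidistribution of circles and quadratic asymptotics in $\Omega_1E_D(1,1)$ are due to Bainbridge \cite{Ba} and Bainbridge, Smillie and Weiss \cite{BSW}. Chaika, Weiss and Ygouf \cite{CWY} extended them to all orbit closures of dimension three. These proofs classify horocycle-invariant measures and give no rate. A power saving is known for lattice surfaces, including the table excluded by \eqref{eq:exception} (see \cite{BNRW}). Nevo, R\"uhr and Weiss \cite{NRW} obtained one for almost every surface in any orbit closure. Their method does not identify any particular surface, and they raise the problem of finding explicit ones. To our knowledge, Theorem~\ref{thm:counting} is the first power saving for specified surfaces which do not cover a lattice surface.

The homogeneous analogue of Theorem~\ref{thm:circles} is Str\"ombergsson's theorem \cite{St} on the space of affine lattices, proved with Kloosterman sums. That space corresponds to $\kk=\Q$. Closed orbits are then dense, and the rate depends on Diophantine properties of the starting point.

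The plan of obtaining an initial gain, amplifying it, and finishing with a spectral gap is taken from homogeneous dynamics; see Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, Lindenstrauss, Mohammadi and Wang \cite{LMW}, and B\'enard and He \cite{BH}. So is the use of a Liouville inequality in a closing lemma \cite{EMV,LMW}. In moduli space, Sanchez \cite{Sa} proved a version of the last step. In the stratum $\Omega_1\M_2(2)$, Rached \cite{Ra} proved a closing lemma and Tang \cite{Ta} studied effective density. Rached also pointed out that infinitely generated Veech groups, which do occur in eigenform loci \cite{Mc1}, are an obstacle in other strata, and asked whether their critical exponents can approach one. Solan \cite{So} proved that they cannot, using the algebraic hull of a Galois conjugate bundle. Theorem~\ref{thm:veech} below is a form of Solan's theorem, for which we include a short proof.

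\section{Nonarithmetic threefolds}\label{sec:background}

From now on $\M$ is a fixed nonarithmetic threefold. In this section we describe its local structure and collect the known results on its dynamics that we need.

\paragraph{Period coordinates.}
Let $x=(X,\omega)\in\M$ have zero set $\Sigma$. Near $x$, the cone over $\M$ is modeled on $V_x\otimes\mathbb C$, where $V_x\subset H^1(X,\Sigma;\R)$ is three-dimensional and defined over $\kk$. It contains the plane $T_x$ spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. The image of $V_x$ in $H^1(X;\R)$ is symplectic \cite{AEM}, and so has dimension two. Hence
\[
V_x=T_x\oplus\R\xi,
\]
where $\xi$ is defined over $\kk$ and vanishes on absolute cycles. Since the zeros are labeled, we may take the same $\xi\in\R^\Sigma/\R$ at every point. In particular, $V_x$ is determined by $x$, and the automorphisms of $x$ act trivially on it. Thus $\M$ is a manifold, and $V$ is a flat vector bundle over it.

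\paragraph{Kernel foliation.}
For $v\in\R^2=\mathbb C$, let $x+v$ be the endpoint of the path starting at $x$ with periods $[\omega]+sv\xi$, $0\le s\le1$, if this path exists in $\M$. Whenever $x+v$ is defined,
\[
(x+v)-v=x\qquad\text{and}\qquad g(x+v)=gx+gv\quad(g\in G).
\]
Fix a right-invariant Riemannian metric on $G$. Give $\M$ the metric for which the derivative of $(g,v)\mapsto g(x+v)$ at $(1,0)$ is an isometry for every $x$. Then $\dist(x,gx)\le\dist(1,g)$ and $\dist(x,x+v)\le|v|$.

In period coordinates, $\mu$ is the product of a Haar measure on the absolute periods and Lebesgue measure on the coefficient of $\xi$. Therefore each partially defined map $x\mapsto x+v$ preserves $\mu$. Moreover, the local diffeomorphism $(g,v)\mapsto g(x+v)$ pulls $\mu$ back to a constant multiple of $dg\,dv$. The constant is independent of $x$ because $\M$ is connected.

\paragraph{Invariant measures and spectral gap.}
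By \cite{EMi}, every ergodic $G$-invariant probability measure on $\M$ is the natural measure on a linear locus. A proper linear sublocus of $\M$ is a closed orbit, which gives:

\begin{theorem}[\cite{EMi}]\label{thm:measures}
The only $G$-invariant probability measure on $\Mo$ is $\mu$.
\end{theorem}

A unitary representation $\pi$ of $G$ has a \emph{spectral gap} if it has no sequence of almost invariant unit vectors. In that case there are $C,\beta>0$ such that
\begin{equation}\label{eq:decay}
|\langle\pi(g)f,f'\rangle|\le C\|g\|^{-\beta}\,\mathcal S(f)\,\mathcal S(f'),
\end{equation}
where $\mathcal S(f)$ is the sum of the norms of $f$ and of its derivative along $K$ (see \cite[\S3.1]{NRW}).

\begin{theorem}[\cite{AG}]\label{thm:AG}
The representation of $G$ on the functions of mean zero in $L^2(\mu)$ has a spectral gap.
\end{theorem}

\paragraph{Recurrence.}
Apply \cite[Proposition~2.13]{EMM} to the empty set and to each of the finitely many closed orbits in $\M$, and add the resulting functions. We obtain:

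\begin{theorem}[\cite{EMM}]\label{thm:margulis}
There are constants $b_0,t_0\ge1$ and a $K$-invariant function $\psi\colon\Mo\to[1,\infty)$ such that $\psi$ is bounded on compact sets, its sublevel sets have compact closure in $\Mo$, and
\[
A_t\psi\le\tfrac14\psi+b_0\qquad\text{for all }t\ge t_0.
\]
\end{theorem}

Let $\K$ be the closure of $\{\psi\le4b_0\}$. For $H\ge1$, define the compact set
\[
\M_H=G_H\K\subset\Mo .
\]

\begin{lemma}\label{lem:recurrence}
Let $\alpha=(\log2)/t_0$, and let $Q\subset\Mo$ be compact. Then $Q\subset\M_H$ for all large $H$. For every $y\in Q$ and every $K$-bi-invariant probability measure $m$ on $G$,
\[
m\{g:gy\notin\M_H\}\le C(Q)H^{-\alpha}.
\]
Also, $\mu(\M\setminus\M_H)\prec H^{-\alpha}$.
\end{lemma}

\begin{proof}
If $\psi(z)>4b_0$, then $A_{t_0}\psi(z)<\psi(z)/2$, so $\psi(a_{t_0}r_\theta z)<\psi(z)/2$ for some $\theta$. After at most $\log_2\psi(z)$ such moves we reach $\K$. Hence $z\in\M_H$ whenever $\psi(z)\le H^\alpha$, which proves the first claim.

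By Theorem~\ref{thm:margulis}, $A_t\psi$ is bounded on $Q$ uniformly in $t\ge0$. The integral $\int\psi(gy)\,dm(g)$ is an average of the numbers $A_t\psi(y)$, so the second claim is Markov's inequality.

For the last claim, take $Q$ to be $K$-invariant and of positive measure. The second claim bounds $\mu\{y\in Q:a_ty\notin\M_H\}$ by $C(Q)H^{-\alpha}$. Now let $t\to\infty$ and use the mixing of $a_t$.
\end{proof}

Fix a compact neighborhood $\K'\subset\Mo$ of $\K$. Choose $\epsilon_0>0$ so small that for every $z\in\K$, the map $v\mapsto z+v$ embeds $\Delta_{2\epsilon_0}$ in $\K'$ and in one of a fixed finite collection of relatively compact period charts. By equivariance,
\begin{equation}\label{eq:grouplaw}
(z+v)+w=z+(v+w)\qquad\text{for }z\in\M_H\text{ and }v,w\in\Delta_{\epsilon_0/H},
\end{equation}
and both sides are defined. Note that $\M_1=\K$.

\section{Growth of Veech groups}\label{sec:veech}

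A lattice in $G$ has about $R^2$ elements in $G_R$. In this section we show that the stabilizers of points in $\Mo$ have fewer (compare \cite{So}).

\begin{theorem}\label{thm:veech}
There is a $\beta>0$ such that for all $y,z\in\K'$ and $R\ge2$,
\[
\#\{g\in G_R:gy=z\}\prec R^{2-\beta}.
\]
\end{theorem}

\paragraph{The conjugate bundle.}
The field $\kk$ is totally real \cite{Fi}, so it has an embedding $\sigma\colon\kk\to\R$ other than the given one. Applying $\sigma$ to $V$ gives a flat bundle $V^\sigma$ with a flat section $\xi^\sigma$, and $G$ acts on $V^\sigma$ by parallel transport. The \emph{algebraic hull} of this cocycle is the smallest algebraic group into which it can be conjugated by a $\mu$-measurable choice of bases. By \cite[Theorem~1.2]{EFW}, the hull consists of all linear maps which fix $\xi^\sigma$ and act symplectically on $V^\sigma/\R\xi^\sigma$. This group is ${\rm SL}_2\R\ltimes\R^2$.

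Let $\Gr\to\Mo$ be the bundle of two-dimensional subspaces of $V^\sigma$. Its fibers are projective planes.

\begin{lemma}\label{lem:nomeasure}
There is no $G$-invariant probability measure on $\Gr$.
\end{lemma}

\begin{proof}
Such a measure would project to $\mu$ by Theorem~\ref{thm:measures}, and its conditional measures on the fibers would form an equivariant family. The action of ${\rm PGL}_3\R$ on probability measures on the projective plane has locally closed orbits and algebraic stabilizers \cite[\S3.2]{Zi}. By the cocycle reduction lemma \cite[Lemma~5.2.11]{Zi}, the algebraic hull would then preserve a probability measure on the fiber.

However, the planes which do not contain $\xi^\sigma$ form an affine plane, on which $\R^2$ acts by translations. The remaining planes form a projective line, on which ${\rm SL}_2\R$ acts in the standard way. Neither action preserves a nonzero finite measure.
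\end{proof}

\paragraph{A uniform spectral gap.}
Each $G$-orbit $O$ is a quotient of $G$ by a discrete group, and we give it the measure induced by Haar measure.

\begin{lemma}\label{lem:gap}
For any countable set of orbits $O_i\subset\Mo$, the representation $\pi=\bigoplus L^2(O_i)$ has a spectral gap.
\end{lemma}

\begin{proof}
A discrete subgroup of $G$ without hyperbolic elements is elementary, and hence amenable. The orbits with such stabilizers contribute a representation weakly contained in $L^2(G)$, which has a spectral gap. We may therefore assume that the stabilizer of each $z\in\bigcup O_i$ contains a hyperbolic element.

The corresponding affine automorphism of $z$ acts on $V_z$ by a map $\gamma$ defined over $\kk$. This map fixes $\xi$, preserves $T_z$, and has no eigenvalue $1$ on $T_z$. So $T_z=(\gamma-1)V_z$ is defined over $\kk$. Affine maps preserve integral cohomology and carry $T_z$ to $T_{gz}$. It follows that $z\mapsto T_z^\sigma$ is a $G$-equivariant section of $\Gr$ over $\bigcup O_i$.

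Suppose that $f_j$ are almost invariant unit vectors. We may assume $f_j\ge0$. Let $\nu_j$ be the probability measure on $\bigcup O_i$ with density $f_j^2$. For each $g$, we have $g_*\nu_j-\nu_j\to0$ in total variation. The same holds for the lifts $\hat\nu_j$ of $\nu_j$ to $\Gr$ by the equivariant section.

We check that some mass stays in a compact set. Let $m$ be the $K$-bi-invariant probability measure on $Ka_{t_0}K$, which is symmetric. Integrating the inequality
\[
2f_j(z)f_j(gz)\le f_j(z)^2\frac{\psi(gz)}{\psi(z)}+f_j(gz)^2\frac{\psi(z)}{\psi(gz)}
\]
over $z$ and $g$, we get
\[
\int\langle\pi(g)f_j,f_j\rangle\,dm(g)\le\int\frac{A_{t_0}\psi}\psi\,d\nu_j
\le\frac14+\int\frac{b_0}\psi\,d\nu_j\le\frac12+b_0\,\nu_j(\K).
\]
The left side tends to $1$, so $\liminf\nu_j(\K)\ge1/(2b_0)$. The part of $\Gr$ over $\K$ is compact. Thus any weak${}^*$ limit of the $\hat\nu_j$ is a nonzero finite invariant measure on $\Gr$, contrary to Lemma~\ref{lem:nomeasure}.
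\end{proof}

\paragraph{Proof of Theorem~\ref{thm:veech}.}
The bound \eqref{eq:decay} holds in $L^2(O)$ with the same $C$ and $\beta$ for all orbits $O\subset\Mo$. Otherwise we could choose for each $i$ an orbit on which it fails with $C=i$ and $\beta=1/i$, and this would contradict Lemma~\ref{lem:gap}. We may take $\beta\le1/2$.

Suppose $y,z\in\K'$ lie on the same orbit, and let $f_y$ and $f_z$ be the indicator functions of $G_2y$ and $G_2z$. They are $K$-invariant and have norm at most $|G_2|^{1/2}$. Hence
\begin{equation}\label{eq:orbitcount}
\int_{G_{4R}}\langle\pi(g)f_y,f_z\rangle\,dg\prec\int_{G_{4R}}\|g\|^{-\beta}\,dg\prec R^{2-\beta}.
\end{equation}
Choose a neighborhood $U\subset G_2$ of the identity such that $u\mapsto ux$ is injective on $U$ for every $x\in\K'$. Let $g_1,\dots,g_l\in G_R$ be distinct elements taking $y$ to $z$. For each $u\in U$, the sets $Ug_iu^{-1}$ are disjoint, lie in $G_{4R}$, and take $uy$ into $G_2z$. So the left side of \eqref{eq:orbitcount} is at least $l\,|U|^2$. \qed

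\medskip
For the rest of the paper we fix $\beta\in(0,1/2]$ so that Theorem~\ref{thm:veech} holds and \eqref{eq:decay} holds for the representation in Theorem~\ref{thm:AG}.

\section{Close returns}\label{sec:closing}

We now show that Theorem~\ref{thm:veech} survives a polynomially small displacement along the kernel foliation.

\begin{theorem}\label{thm:returns}
There is an integer $n_0\ge1$ such that the following holds for all large $H$ and all $R\ge H$. If $y,z\in\M_H$ and $\delta=(HR)^{-n_0}$, then
\[
\#\{(g,v)\in G_R\times\Delta_\delta:gy=z+v\}\prec H^4R^{2-\beta}.
\]
\end{theorem}

The proof rests on a closing lemma. In this section $d=[\kk:\Q]$.

\begin{lemma}\label{lem:closing}
For all large $S$ and all $z\in\K$, there is a vector $u$ with $|u|\le S^{-2}$ which has the following property. If $g\in G_S$ and $gz=z+v$ with $|v|\le S^{-6d}$, then $g$ fixes $z+u$.
\end{lemma}

\begin{proof}
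We work in one of the finitely many charts fixed in \S\ref{sec:background}, containing $z+\Delta_{2\epsilon_0}$. It identifies the cohomology groups of all its surfaces. Fix a basis $e_1,e_2,\xi$ of $V$ defined over $\kk$. In this basis the periods of $z$ form a $2\times3$ matrix $(\Pi\mid\Pi w)$, where $\Pi\in{\rm GL}_2\R$ and $w\in\R^2$. The quantities $\Pi$, $\Pi^{-1}$ and $w$ are bounded. The periods of $z+v$ are $(\Pi\mid\Pi w+v)$.

Suppose $gz=z+v$ as in the statement. Pullback by the affine map $z\to z+v$ is an automorphism $\gamma$ of $H^1(X,\Sigma;\Z)$ which preserves $V$ and fixes $\xi$. To bound it, we use the norm
\begin{equation}\label{eq:agy}
\|\zeta\|_x=\sup_I\frac{|\zeta(I)|}{\operatorname{length}(I)}
\end{equation}
on relative cohomology, where $I$ runs over the saddle connections of $x$. This norm is continuous in $x$ \cite[\S2.2]{AGY}. The affine map stretches saddle connections by at most $S$, so the entries of the integer matrix $\gamma$ are $\prec S$.

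Write $\gamma e_i=\sum_jA_{ij}e_j+c_i\xi$. The entries of $A$ and $c$ are fixed $\kk$-linear combinations of the entries of $\gamma$. They therefore lie in $\kk$, have a fixed common denominator, and have all their Galois conjugates $\prec S$. Comparing periods gives
\[
(\Pi\mid\Pi w+v)\begin{pmatrix}A&c\\0&1\end{pmatrix}=(g\Pi\mid g\Pi w),
\]
that is,
\begin{equation}\label{eq:affine}
g=\Pi A\Pi^{-1}\qquad\text{and}\qquad(A-1)w-c=\Pi^{-1}v .
\end{equation}

Let $\mathcal L$ be the set of affine functions on $\R^2$ which occur as a coordinate of $w'\mapsto(A-1)w'-c$ for some such $g$. By \eqref{eq:affine}, $\lambda(w)\prec S^{-6d}$ for all $\lambda\in\mathcal L$. We claim that these functions have a common zero near $w$.

Regard each $\lambda$ as a row of three coefficients. A minor of size $i$ formed from these rows has bounded denominator, and all its conjugates are $\prec S^i$. Taking the norm to $\Q$ shows that the minor is either zero or at least a constant times $S^{-i(d-1)}$ in absolute value.

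Choose $\lambda_1,\dots,\lambda_j\in\mathcal L$, with $0\le j\le2$, whose linear parts are a basis for the span of all the linear parts. Let $\mathfrak m$ be a nonzero minor of size $j$ of these linear parts, with $\mathfrak m=1$ if $j=0$. By Cramer's rule, $\lambda_1,\dots,\lambda_j$ have a common zero $w_0$ with
\[
|w_0-w|\prec S^{2(d-1)}\cdot S\cdot S^{-6d}=S^{-4d-1}.
\]
Then $\lambda(w_0)\prec S^{-4d}$ for every $\lambda\in\mathcal L$. The function $\lambda-\lambda(w_0)$ is a linear combination of the $\lambda_i$, so $\pm\mathfrak m\,\lambda(w_0)$ is a minor of size $j+1$. It is $\prec S^{2-4d}$, which for large $S$ is below the bound $S^{-3(d-1)}$. Thus $\lambda(w_0)=0$, and the claim is proved.

Let $u=\Pi(w_0-w)$, so that $|u|\le S^{-2}$ for large $S$. From \eqref{eq:affine} and $(A-1)w_0=c$ we get $v+gu=u$. Since $|gu|\le S^{-1}$, we may apply \eqref{eq:grouplaw} and conclude that
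\[
g(z+u)=(z+v)+gu=z+u .\qedhere
\]
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:returns}.}
Let $n_1=12d+3$. We first take $y,z\in\K$ and $R$ large, and count the solutions of $gy=z+v$ with $g\in G_R$ and $|v|\le R^{-n_1}$. Here $g$ determines $v$.

Fix one solution $(g_0,v_0)$, if there is any. For any solution $(g,v)$, the element $g'=gg_0^{-1}$ lies in $G_{R^2}$, and
\[
g'z=z+(v-g'v_0),\qquad|v-g'v_0|\le2R^{2-n_1}\le R^{-12d}.
\]
By Lemma~\ref{lem:closing} with $S=R^2$, all of these elements fix one surface $z_0=z+u$, with $|u|\le R^{-4}$. Both $z_0$ and
\[
y_0=g_0^{-1}z_0=y+g_0^{-1}(u-v_0)
\]
lie in $\K'$, and every solution satisfies $gy_0=z_0$. By Theorem~\ref{thm:veech}, the number of solutions is $\prec R^{2-\beta}$.

In general, write $y=g_1y'$ and $z=g_2z'$ with $g_1,g_2\in G_H$ and $y',z'\in\K$. The equation becomes $g_2^{-1}gg_1y'=z'+g_2^{-1}v$. With $n_0=2n_1+1$, the previous case applies with $H^2R$ in place of $R$. \qed

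\section{Correlations along the kernel foliation}\label{sec:correlations}

In this section we show that averaging over large balls in $G$ spreads any density along the kernel foliation.

By a \emph{density} we mean a bounded measurable function $F\ge0$ on $\M$ with $\int F\,d\mu\le1$. None of our constants will depend on $\sup F$. We set $F(z+v)=0$ when $z+v$ is undefined. For $g\in G$ and a measure $m$ on $G$, let
\[
F^g(z)=F(g^{-1}z),\qquad m*F=\int F^g\,dm(g),\qquad S_rF(z)=\int_{\Delta_r}F(z+v)\,dv .
\]

\begin{theorem}\label{thm:flat}
Let $B=4n_0+6$. For every integer $M\ge B$ there are positive integers $k$ and $n$ with the following property. Let $Q\subset\Mo$ be compact, let $H$ be sufficiently large, and set
\[
m^*=m_H^{*(n-1)}*m_{H^k},\qquad r=H^{-M}.
\]
Then for every density $F$ supported in $Q$ there is a density $F'\le m^*\!*F$, supported in $\M_H$, such that
\[
\|m^*\!*F-F'\|_1\prec H^{-\alpha}\qquad\text{and}\qquad\|r^{-2}S_rF'\|_2^2\prec H^B .
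\]
The implied constants depend on $Q$ and $M$.
\end{theorem}

The important point is that $B$ does not depend on $M$, so that $H^B$ is an arbitrarily small power of $1/r$.

\paragraph{Pair correlation.}
For a density $F$, define
\[
q_F(v)=\int F(z)F(z+v)\,d\mu(z),\qquad C_F(r)=\int_{\Delta_r}q_F(v)\,dv=\int F\cdot S_rF\,d\mu .
\]
The quantity $C_F(r)$ is increasing in both $F$ and $r$. In the next three lemmas, $H$ is large and $F$ is a density supported in $\M_H$.

\begin{lemma}\label{lem:compare}
If $r\le\epsilon_0/H$, then $r^2C_F(r)\le\|S_rF\|_2^2\le\pi r^2C_F(2r)$.
\end{lemma}

\begin{proof}
For $v,w\in\Delta_r$, the substitution $y=z+v$ and \eqref{eq:grouplaw} give
\[
\int F(z+v)F(z+w)\,d\mu(z)=q_F(w-v).
\]
Hence $\|S_rF\|_2^2=\int\Area(\Delta_r\cap(\Delta_r+u))\,q_F(u)\,du$. This area is at most $\pi r^2$, vanishes for $|u|>2r$, and is at least $r^2$ for $|u|\le r$.
\end{proof}

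\begin{lemma}\label{lem:initial}
If $R\ge H$ and $\tilde F=\one_{\M_H}\cdot(m_R*F)$, then
\[
C_{\tilde F}\big((HR)^{-n_0}\big)\prec H^4R^{-\beta}.
\]
\end{lemma}

\begin{proof}
Let $\delta=(HR)^{-n_0}$ and $z\in\M_H$. We have
\[
S_\delta\tilde F(z)\le\frac1{|G_R|}\int_{G_R}\int_{\Delta_\delta}F(g^{-1}(z+v))\,dv\,dg .
\]
The map $(g,v)\mapsto g^{-1}(z+v)$ pulls $\mu$ back to a fixed multiple of $dg\,dv$. By Theorem~\ref{thm:returns}, its fibers over $\M_H$ have $\prec H^4R^{2-\beta}$ points. So $S_\delta\tilde F(z)\prec H^4R^{-\beta}$, and we integrate this against $\tilde F$.
\end{proof}

\begin{lemma}\label{lem:recursion}
If $\tilde F=\one_{\M_H}\cdot(m_H*F)$ and $r\le\epsilon_0/H$, then
\[
C_{\tilde F}(r)\prec\sum_{1\le2^i\le4H^2}2^{-i}\,C_F(2^ir/H).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compare} and the convexity of the squared norm,
\[
C_{\tilde F}(r)\le r^{-2}\int\|S_r(\one_{\M_H}F^g)\|_2^2\,dm_H(g)\le\pi\int C_{F^g}(2r)\,dm_H(g).
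\]
Since $q_{F^g}(v)=q_F(g^{-1}v)$, the last integral equals
\[
\int_{\R^2}p(v)\,q_F(v)\,dv,\qquad\text{where }p(v)=m_H\{g:|gv|\le2r\}.
\]
Clearly $p\le1$, and $p(v)=0$ for $|v|>2rH$. By looking at the first coordinate, we see that the set of $\theta$ with $|a_sr_\theta v|\le2r$ has measure $\prec re^{-s}/|v|$. In polar coordinates on $G$, the radial part of Haar measure is $\sinh(2s)\,ds$. Therefore
\[
p(v)\prec H^{-2}\int_0^{\log H}\frac{re^{-s}}{|v|}\,e^{2s}\,ds\prec\frac r{H|v|}.
\]
The lemma follows by cutting $\R^2$ along the circles of radius $2^ir/H$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:flat}.}
Choose $k$ with $\beta k\ge2M$, and set
\[
l=(k+1)n_0+2,\qquad n=2+2l+4M,\qquad\rho_0=H^{-2n_0}.
\]
Take $H$ so large that $Q\subset\M_H$. Define
\[
F_1=\one_{\M_H}\cdot(m_{H^k}*F),\qquad F_{j+1}=\one_{\M_H}\cdot(m_H*F_j),
\]
and let $F'=F_n$. The mass discarded in forming $F_j$ is at most the mass of $m_H^{*(j-1)}*m_{H^k}*F$ outside $\M_H$. This is $\prec H^{-\alpha}$ by Lemma~\ref{lem:recurrence}, which proves the first estimate.

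Write $C_j=C_{F_j}$. Lemma~\ref{lem:initial} gives
\begin{equation}\label{eq:start}
C_1(H^{2-l})\prec H^{4-2M}\qquad\text{and}\qquad C_j(\rho_0)\prec H^4\quad(j\ge2).
\end{equation}
We claim that for $2\le j\le n$ and $0<\rho\le\rho_0$,
\begin{equation}\label{eq:induction}
C_j(\rho)\prec H^{4-2M}+H^{4+l-(j-2)/2}\rho+H^B\rho^2 .
\end{equation}

Let $j=2$. If $\rho\le H^{-l}$, then Lemma~\ref{lem:recursion} and \eqref{eq:start} give $C_2(\rho)\prec C_1(4H\rho)\prec H^{4-2M}$. If $\rho>H^{-l}$, then $C_2(\rho)\prec H^4\le H^{4+l}\rho$.

Now assume \eqref{eq:induction} for some $j$. If $\rho>\rho_0/(4H)$, then \eqref{eq:start} and the choice of $B$ give $C_{j+1}(\rho)\prec H^4\prec H^B\rho^2$. Otherwise all the radii $2^i\rho/H$ in Lemma~\ref{lem:recursion} are at most $\rho_0$, and we may insert \eqref{eq:induction}. Summing over $1\le2^i\le4H^2$, we have
\[
\sum2^{-i}\le2,\qquad
\sum2^{-i}\,\frac{2^i\rho}H\prec\frac{\rho\log H}H\prec\frac\rho{H^{1/2}},\qquad
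\sum2^{-i}\left(\frac{2^i\rho}H\right)^2\le8\rho^2 .
\]
This proves \eqref{eq:induction} for $j+1$. The constant grows at each step, but the number of steps depends only on $M$.

Taking $j=n$ and $\rho=2r=2H^{-M}$, we get $C_n(2r)\prec H^Br^2$. The second estimate now follows from Lemma~\ref{lem:compare}. \qed

\section{Equidistribution of large circles}\label{sec:circles}

In this section we prove Theorem~\ref{thm:circles}. We may assume that $\int\phi\,d\mu=0$ and $\|\phi\|_{\Lip}\le1$. We will split the time as $t=T+\tau$. The first part is used to spread the circle out, and the second is transferred to the test function.

\paragraph{The test function.}
For $\tau\ge0$, let
\[
\Phi(z)=\int_0^1\phi(a_\tau h_sz)\,ds .
\]

\begin{lemma}\label{lem:Phi}
The following estimates hold uniformly in $\tau$.
\begin{enumerate}
\item $\|\Phi\|_2\prec e^{-\beta\tau}$.
\item $\Phi(z+v)-\Phi(z)\prec e^\tau|v|$ whenever $z+v$ is defined.
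\item $\Phi(gz)-\Phi(z)\prec\dist(1,g)$ for $g$ near the identity.
\item For every $T\ge0$, every $x\in\M$ and every arc $\Theta$,
\[
\int_\Theta\phi(a_{T+\tau}r_\theta x)\,d\theta-\int_\Theta\Phi(a_Tr_\theta x)\,d\theta\prec e^{-2T}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:decay} and Theorem~\ref{thm:AG},
\[
\|\Phi\|_2^2=\int_0^1\!\!\int_0^1\langle\phi\circ h_{e^{2\tau}(s-s')},\phi\rangle\,ds\,ds'
\prec\int_0^1(e^{2\tau}s)^{-\beta}\,ds\prec e^{-2\beta\tau}.
\]
The second estimate holds because $|a_\tau h_sv|\le2e^\tau|v|$.

For the other two, note that if $b$ is lower triangular and $b=1+O(\eta)$, then $a_tba_{-t}=1+O(\eta)$ for all $t\ge0$. Suppose $g=(g_{ij})=1+O(\eta)$. Then $h_sg=b_sh_{s'}$, where $b_s=1+O(\eta)$ is lower triangular and
\[
s'=\frac{g_{12}+sg_{22}}{g_{11}+sg_{21}}.
\]
On $[0,1]$ we have $s'=s+O(\eta)$ and $ds'/ds=1+O(\eta)$, so a change of variable gives the third estimate.

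Finally, $a_\tau h_sa_T=a_{T+\tau}h_{se^{-2T}}$. We can write $h_{se^{-2T}}=b\,r_{\theta'}$, where $b=1+O(e^{-2T})$ is lower triangular and $\theta'\prec e^{-2T}$. Removing $b$ and shifting $\Theta$ by $\theta'$ each change the integral by $O(e^{-2T})$.
\end{proof}

\paragraph{Thickened arcs.}
For small $\eta>0$, let $\chi$ be normalized Haar measure on the ball of radius $\eta$ about $1\in G$. Let $\lambda$ be the image of $\chi\times d\theta/2\pi$ under the map $(g,\theta)\mapsto ga_Tr_\theta$, where $\theta\in\Theta$.

\begin{lemma}\label{lem:domination}
Suppose $H\ge4$ and $2e^T=H^k(H/4)^{n-1}$, and let $m^*$ be as in Theorem~\ref{thm:flat}. Then $\lambda\le C(n)\,\eta^{-3}m^*$.
\end{lemma}

\begin{proof}
The measure $\lambda$ is supported in $G_{2e^T}$. Its density at $g$ is at most a constant times $\eta^{-3}$ times the measure of the set of $\theta$ with $gr_{-\theta}a_{-T}\in G_2$. Any two such angles satisfy $\|a_Tr_{\theta-\theta'}a_{-T}\|\le4$, and so $|\sin(\theta-\theta')|\le4e^{-2T}$. Thus $\lambda\le C\eta^{-3}m_{2e^T}$.

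It remains to iterate the inequality $m_{RS/4}\le C\,m_R*m_S$, valid for $R,S\ge4$. To prove it, use the polar decomposition to write $g\in G_{RS/4}$ as $g_1g_2$, with $g_1\in G_{R/2}$ and $g_2\in G_{S/2}$. Then $g=(g_1u)(u^{-1}g_2)$ for each $u\in G_2$. So the density of $m_R*m_S$ at $g$ is at least $|G_2|/(|G_R||G_S|)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:circles}.}
Fix an integer $M$ with $\beta(M-1)\ge B$, and take $k$ and $n$ from Theorem~\ref{thm:flat}. Implied constants may now depend on $Q$. We may assume $t$ is large. Define $H$, $T$, $\tau$, $r$ and $\eta$ by
\[
t=T+\tau,\quad2e^T=H^k(H/4)^{n-1},\quad e^\tau=H^{M-1},\quad r=H^{-M},\quad\eta=H^{-\alpha/4}.
\]
Then $e^t$ is a constant multiple of $H^{k+n+M-2}$.

Fix a compact neighborhood $Q'\subset\Mo$ of $Q$. Given $x\in Q$, choose a density $F$ of mass one, supported in $Q'$ and so close to $x$ that $|\Phi(gy)-\Phi(gx)|\le\eta$ for all $y$ in its support and all $g\in G_{2e^T}$. By parts 3 and 4 of Lemma~\ref{lem:Phi},
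\begin{equation}\label{eq:smoothed}
\frac1{2\pi}\int_\Theta\phi(a_tr_\theta x)\,d\theta=\int(\lambda*F)\,\Phi\,d\mu+O(\eta).
\end{equation}

Let $F'$ be given by Theorem~\ref{thm:flat} for $Q'$ and $F$, and set
\[
F''=\min\big(\lambda*F,\;C(n)\,\eta^{-3}F'\big).
\]
This is a density supported in $\M_H$. By Lemma~\ref{lem:domination},
\[
\|\lambda*F-F''\|_1\le C(n)\,\eta^{-3}\|m^*\!*F-F'\|_1\prec\eta^{-3}H^{-\alpha}=\eta .
\]
So we may replace $\lambda*F$ by $F''$ in \eqref{eq:smoothed}.

The point $z+v$ is defined for all $z\in\M_H$ and $v\in\Delta_r$, and $e^\tau r=H^{-1}$. By part 2 of Lemma~\ref{lem:Phi} and the symmetry of $S_r$,
\[
\int F''\,\Phi\,d\mu=\frac1{\pi r^2}\int F''\,S_r\Phi\,d\mu+O(H^{-1})
=\frac1{\pi r^2}\int(S_rF'')\,\Phi\,d\mu+O(H^{-1}).
\]
By Theorem~\ref{thm:flat} and part 1 of Lemma~\ref{lem:Phi}, the main term on the right is
\[
\prec\eta^{-3}\,\|r^{-2}S_rF'\|_2\,\|\Phi\|_2\prec H\cdot H^{B/2}\cdot H^{-\beta(M-1)}\le H^{-1}.
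\]
Thus the left side of \eqref{eq:smoothed} is $\prec\eta$. The theorem follows with
\[
\kappa_0=\frac\alpha{4(k+n+M-2)},
\]
which does not depend on $Q$. \qed

\section{Counting functions}\label{sec:counting}

In this section we deduce Theorem~\ref{thm:counting} by the method of Eskin and Masur \cite{EMa}, using a triangle as in \cite{NRW}. Let
\[
W=\{(v_1,v_2):|v_1|\le v_2\le1\}\qquad\text{and}\qquad f(z)=\#(\Lambda(z)\cap W).
\]
Since $W$ has area one, the Siegel--Veech formula \cite{Ve} gives $\int f\,d\mu=2c$. The function $f$ is neither bounded nor continuous, so Theorem~\ref{thm:circles} does not apply to it directly.

\paragraph{Large values.}
Let $\ell(z)$ be the length of a shortest saddle connection on $z$. We use three facts from \cite[\S5]{EMa} and \cite{Ve}, in the form stated in \cite[\S2]{NRW}. First, $f\le C(s)\ell^{-s}$ for every $s>1$. Second, for $1\le s<2$, the averages $A_t\ell^{-s}$ are bounded on compact sets, uniformly in $t\ge0$. Third, $\ell^{-s}\in L^1(\mu)$ for $1\le s<2$. In particular $f^{3/2}\prec\ell^{-15/8}$, and for compact $Q$,
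\begin{equation}\label{eq:moments}
\sup_{t\ge0}\,\sup_{x\in Q}A_t(f^{3/2})(x)<\infty,\qquad\int f^{3/2}\,d\mu<\infty .
\end{equation}

\paragraph{Discontinuities.}
The function $f$ jumps when a holonomy vector crosses $\partial W$. It can also jump when a zero runs into a saddle connection. Let $E_\rho$ be the set of $z\in\M$ such that $f$ is not constant on the open ball of radius $\rho$ about $z$.

\begin{lemma}\label{lem:jumps}
There is a $\delta\in(0,1]$ such that $\mu(E_\rho)\prec\rho^\delta$.
\end{lemma}

\begin{proof}
Let $e$ be the rank of $H_1(X,\Sigma;\Z)$. We may assume $\rho$ is small, and we set $H=\rho^{-1/(2e+4)}$.

Cover $\K$ by finitely many sets $G_2(z_i+\Delta_{\epsilon_0})$ with $z_i\in\K$. Fix a small ball $U$ about $1\in G$, and let $U'$ be the ball of twice the radius. Cover $G_{2H}$ by $\prec H^2$ sets $Ug_j$ with $g_j\in G_{2H}$. Then $\M_H$ is covered by the images of $U\times\Delta_{\epsilon_0}$ under $\prec H^2$ maps
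\[
\Psi\colon U'\times\Delta_{2\epsilon_0}\to\M,\qquad\Psi(g,v)=gg_j(z_i+v).
\]
Each $\Psi$ pulls $\mu$ back to a fixed multiple of $dg\,dv$, and contracts tangent vectors by a factor $\prec H$. So a path of length at most $\rho$ which starts at $\Psi(p)$, with $p\in U\times\Delta_{\epsilon_0}$, lifts to a path from $p$ of length $\prec H\rho$.

Fix $\Psi$, and use it to identify the relative homology groups of the surfaces $\Psi(p)$. A saddle connection or closed geodesic of length at most $2$ on $\Psi(g,v)$ has length $\prec H$ on $z_i+v$. By the continuity of \eqref{eq:agy}, its class lies in a fixed set $\mathcal C$ of $\prec H^e$ classes. The holonomy of $\gamma\in\mathcal C$ is
\[
\hol_\gamma(g,v)=gg_j\big(\hol_\gamma(z_i)+\xi(\gamma)v\big).
\]
Consider the functions $\det(\hol_\gamma,\hol_{\gamma'})$ and $\lambda(\hol_\gamma)$, where $\gamma,\gamma'\in\mathcal C$ and $\lambda$ is one of the three affine functions defining the sides of $W$. Let $Z$ be the union of the zero sets of those functions which do not vanish identically.

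We claim that $f\circ\Psi$ is locally constant at each $p\notin Z$. Every saddle connection or cylinder on $\Psi(p)$ persists on nearby surfaces and keeps its type. None has holonomy on $\partial W$, because a nonzero holonomy vector cannot stay on a line as $g$ varies. So it suffices to show that no new objects with holonomy in $W$ appear.

Suppose $p_m\to p$, and let $I_m$ be a saddle connection of length at most $2$ on $\Psi(p_m)$. Along a subsequence, the $I_m$ converge to a chain of saddle connections on $\Psi(p)$, all pointing in the same direction. Since $p\notin Z$, the links of this chain remain parallel on $\Psi(p_m)$. The angles between consecutive links are odd multiples of $\pi$, so the chain is a geodesic on $\Psi(p_m)$. For large $m$ it is homotopic to $I_m$ with endpoints fixed. The flat metric is nonpositively curved, so the chain equals $I_m$. Hence it has only one link, and $I_m$ is the continuation of a saddle connection on $\Psi(p)$.

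Next, a cylinder on $\Psi(p_m)$ with holonomy in $W$ is bounded by a closed chain of such saddle connections, with angle $\pi$ on the side of the cylinder at each vertex. Along a subsequence, this is the continuation of a fixed chain on $\Psi(p)$, which has the same angles. That chain bounds a cylinder on $\Psi(p)$ whose continuation is the given one. This proves the claim.

Use $v$ and three of the entries of $g$ as coordinates. Then $Z$ lies in a union of $\prec H^{2e}$ zero sets of nonzero polynomials of bounded degree. In a bounded region, the $\varepsilon$-neighborhood of such a set has volume $\prec\varepsilon$, with a constant depending only on the degree and the region \cite{Wo}. Together with Lemma~\ref{lem:recurrence}, this gives
\[
\mu(E_\rho)\prec H^2\cdot H^{2e}\cdot H\rho+H^{-\alpha}=H^{-1}+H^{-\alpha}.
\]
We take $\delta=\alpha/(2e+4)$.
\end{proof}

\begin{lemma}\label{lem:average}
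There is a $\kappa\in(0,1)$ such that
\[
\int_\Theta f(a_tr_\theta x)\,d\theta=2c\,|\Theta|+O(e^{-\kappa t}),
\]
uniformly in $\Theta$, and in $x$ on compact subsets of $\Mo$.
\end{lemma}

\begin{proof}
Let $\rho=e^{-\kappa_0t/2}$, $Y=\rho^{-\delta/2}$, and $f_Y=\min(f,Y)$. Since $0\le f-f_Y\le Y^{-1/2}f^{3/2}$, the bounds \eqref{eq:moments} allow us to replace $f$ by $f_Y$, both on the arc and in $\int f\,d\mu$, at a cost of $O(Y^{-1/2})$. Define
\[
\phi^+(z)=\sup_{z'}\Big(f_Y(z')-\frac Y\rho\dist(z,z')\Big),\qquad
\phi^-(z)=\inf_{z'}\Big(f_Y(z')+\frac Y\rho\dist(z,z')\Big).
\]
Then $0\le\phi^-\le f_Y\le\phi^+\le Y$ and $\|\phi^\pm\|_{\Lip}\le2Y/\rho$, and $\phi^+=\phi^-$ outside $E_\rho$. Apply Theorem~\ref{thm:circles} to $\phi^\pm$. By Lemma~\ref{lem:jumps}, the total error is at most a constant times
\[
Y^{-1/2}+Y\rho^\delta+Y\rho^{-1}e^{-\kappa_0t}\le3\rho^{\delta/4}.
\]
So we may take $\kappa=\kappa_0\delta/8$.
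\end{proof}

\paragraph{Proof of Theorem~\ref{thm:counting}.}
Let $\vartheta=\arctan e^{-2t}$. The triangle $a_{-t}W$ lies between the two sectors of angle $2\vartheta$ about the vertical axis with radii $e^t$ and $e^t/\cos\vartheta$. Let $\Theta^+$ and $\Theta^-$ be the arcs obtained from $\pi/2-\Theta$ by adding and removing $\vartheta$ at each end; they may be the whole circle or empty. Considering each vector of $\Lambda(x)$ separately, we find
\begin{align*}
4\vartheta\,N(x,e^t,\Theta)&\le\int_{\Theta^+}f(a_tr_\theta x)\,d\theta,\\
4\vartheta\,N(x,e^t/\cos\vartheta,\Theta)&\ge\int_{\Theta^-}f(a_tr_\theta x)\,d\theta .
\end{align*}
By Lemma~\ref{lem:average}, both integrals are $2c|\Theta|+O(e^{-\kappa t})$. Given a large $L$, use the first inequality with $e^t=L$ and the second with $e^t/\cos\vartheta=L$. In both cases $1/\vartheta=L^2+O(1)$, and the theorem follows. \qed

\section{Applications to billiards}\label{sec:billiards}

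It remains to pass from surfaces to tables, following the last section of \cite{Ba}.

\paragraph{Unfolding.}
Four reflected copies of $P=P(a,b,t)$ glue together to form a genus two surface $U(P)$ of area $4\Area(P)$. The table is the quotient of $U(P)$ by a group $(\Z/2)^2$, which consists of the identity, two reflections, and the hyperelliptic involution. The tip of the barrier lifts to the two zeros, and the six corners lift to the Weierstrass points.

The reflection in the horizontal sides fixes each zero, while the reflection in the vertical sides exchanges them. So a trajectory from the tip to itself is odd exactly when its lifts join distinct zeros. It enters a corner exactly when its lifts are preserved by the hyperelliptic involution.

Now discard the finitely many horizontal and vertical objects. Each of the two reflections changes the slope of every remaining object, and the hyperelliptic involution preserves every cylinder. Thus a band of periodic trajectories corresponds to two cylinders on $U(P)$. An odd trajectory which enters a corner corresponds to two invariant saddle connections, and any other odd trajectory corresponds to two exchanged pairs. For each of the three counting functions, we conclude that
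\begin{equation}\label{eq:unfolding}
N(P,L)=\frac12\,N\left(x_P,\frac L{\sqrt{4\Area(P)}}\right)+O(1),
\end{equation}
where $x_P$ is $U(P)$ rescaled to have unit area.

\paragraph{Proof of Theorem~\ref{thm:billiards}.}
For $a$ and $b$ as in the theorem, $x_P$ lies in $\Omega_1E_D(1,1)$ for a nonsquare $D$, and it lies on the orbit of the decagon only for the parameters excluded by \eqref{eq:exception} \cite{Ba}. Changing $t$ does not change the absolute periods, so $D$ depends only on $a$ and $b$. The theorem now follows from Corollary~\ref{cor:genus2} and \eqref{eq:unfolding}. \qed

\begin{remark}
Our leading terms agree with those printed in \cite[Theorem~1.1]{Ba} when the area there is read as the area of $U(P)$. That statement selects saddle connections by asking that they not bound a cylinder. We use oddness because it corresponds exactly to the condition on $U(P)$ for which the constants were computed.
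\end{remark}

\end{document}
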